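# A short proof of the Amrutam–Hartman co-amenability theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Amrutam and Hartman proved that if a countable group Γ has a Zimmer amenable, singular hereditary action, then every non-trivial invariant subalgebra of $C_r^*(\Gamma)$ or $L(\Gamma)$ is co-amenable. We prove this with one inequality for two unit vectors and one averaging formula. We also shorten the proof of their theorem on intermediate algebras. A separate, longer argument shows that the co-amenability conclusion holds exactly when every proper quotient of Γ is amenable.

## 1. Introduction

Let Γ be a countable group, acting on $\ell^2\Gamma$ by $\lambda_g\delta_h=\delta_{gh}$ and $\rho_g\delta_h=\delta_{hg^{-1}}$. For operator algebras and their states, *invariant* means invariant under conjugation by all $\lambda_g$. An invariant $*$-subalgebra $A\subset L(\Gamma)$ is *non-trivial* if $A\not\subset\mathbb C1$. It is *co-amenable* if its commutant $A'\subset\mathbb B(\ell^2\Gamma)$ has an invariant state.

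**Theorem 1** ([AH, Theorem 1.1]). *Suppose that Γ has a Zimmer amenable non-singular action on $(B,\nu)$ with the singular hereditary property (SH). Then every non-trivial invariant $C^*$-subalgebra of $C_r^*(\Gamma)$, and every non-trivial invariant von Neumann subalgebra of $L(\Gamma)$, is co-amenable.*

### Previous work

Kalantar and Panagopoulos [KP] proved the conclusion for higher rank lattices, using the noncommutative Nevo–Zimmer theorem. Later papers classify the invariant subalgebras for particular classes of groups, for example by character rigidity [DJ] or by the absence of mixed identities [AKP].

The only proof of Theorem 1 in full generality that I know is that of [AH]. It applies SH to the relative commutant of the subalgebra in $L^\infty(B)\rtimes\Gamma$, and has two parts.

1. The singular case is excluded by building three compatible separable models, running two Cauchy–Schwarz limit arguments in almost every fibre, and passing to ultraweak closures.
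2. The invariant state comes from Zimmer's theorem that the crossed product is injective, together with a multiplicative domain lemma.

### What is new

**Section 2 is the simpler proof, and is complete by itself.** We keep the idea, from [KP, AH], of looking at the relative commutant, and replace both parts.

- Part 1 becomes a two-dimensional eigenvalue computation involving a single unitary. It gives a uniform bound in place of the qualitative principle that singularity kills Fourier coefficients [HK, AH].
- Part 2 becomes a formula: the invariant state is the average of the diagonal of an operator. The verification adapts Schwartz's classical averaging over an amenable group.

The proof uses no injectivity theorem, complete positivity or multiplicative domain, and no lemma of [AH]. It treats the $C^*$ and von Neumann cases together, by the bicommutant reduction noted in [AH].

The other two sections are supplements. Section 3 gives a short proof of [AH, Theorem 1.2]. Section 4 shows that if Γ has trivial amenable radical, then every invariant von Neumann subalgebra of $L(\Gamma)$ comes from a normal subgroup. This answers a question recorded as open in [JX], and gives the optimal hypothesis for Theorem 1.

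## 2. Proof of Theorem 1

### Definitions

**The crossed product.** We use the standard description [Ta, §X.1] of $L^\infty(B)\rtimes\Gamma$ as the algebra of bounded, weakly measurable functions $x:B\to\mathbb B(\ell^2\Gamma)$, modulo null sets, such that
$$x(gb)=\rho_g\,x(b)\,\rho_g^*\qquad(g\in\Gamma).$$
Here $L(\Gamma)$ consists of the constant functions, and $f\in L^\infty(B)$ acts at $b$ by $\delta_h\mapsto f(hb)\delta_h$. The canonical expectation is $E(x)(b)=\langle x(b)\delta_e,\delta_e\rangle$. Thus
$$E(\lambda_g^*x\lambda_g)(b)=\langle x(b)\delta_g,\delta_g\rangle=E(x)(gb).\tag{1}$$

**SH.** Let $N$ be an invariant von Neumann subalgebra of the crossed product. On a separable, ultraweakly dense, invariant unital $C^*$-subalgebra $N_0\subset N$, the formula $\theta_b(x)=E(x)(b)$ defines a state for almost every $b$. We call $N$ *singular* if, for every $g\ne e$ and almost every $b$, there are $0\le x_i\le1$ in $N_0$ with
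$$\theta_b(x_i)\to1,\qquad\theta_b(\lambda_g^*x_i\lambda_g)\to0.$$
An ergodic action has *SH* if every such $N$ is singular or satisfies $E(N)=\mathbb C$.

The introduction of [AH] states the second alternative in the weaker form "$\nu\circ E$ is invariant on $N$". This section uses only that weaker form, and does not use ergodicity.

**Amenability.** We need only a unital positive map $P:\ell^\infty(\Gamma)\to L^\infty(B)$ with
$$P\big(f(g\,\cdot)\big)(b)=P(f)(gb).\tag{2}$$
It comes directly from Zimmer's definition [Z]. For each separable, translation-invariant unital $C^*$-subalgebra $D\subset\ell^\infty(\Gamma)$, that definition gives an equivariant measurable map from $B$ to the state space of $D$. This is an equivariant unital positive map $D\to L^\infty(B)$. Let $P$ be a pointwise weak\* cluster point of these maps as $D$ increases.

### The proof

Let $A$ be the given algebra and put $M=A''\subset L(\Gamma)$, so that $M'=A'$. The relative commutant
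$$N=\{x\in L^\infty(B)\rtimes\Gamma:\ x(b)\in M'\text{ for almost every }b\}$$
is an invariant von Neumann algebra.

**Step 1: $N$ is not singular.** Choose a non-scalar unitary $u\in M$. It has a Fourier coefficient with $c=|\langle u\delta_e,\delta_g\rangle|>0$ and $g\neq e$.

Let Δ be the difference of the rank-one projections onto $u\delta_e$ and $\delta_g$. It has rank at most two and trace $0$, and $\operatorname{Tr}\Delta^2=2-2c^2$. So its non-zero eigenvalues, if any, are $\pm\sqrt{1-c^2}$. If $T\in M'$ and $0\le T\le1$, then $T=u^*Tu$, and hence
$$|\langle T\delta_e,\delta_e\rangle-\langle T\delta_g,\delta_g\rangle|=|\operatorname{Tr}(T\Delta)|\le\sqrt{1-c^2}<1.\tag{3}$$
Take $T=x(b)$ and use (1). Since $N_0$ is separable, for almost every $b$ we get $|\theta_b(x)-\theta_b(\lambda_g^*x\lambda_g)|\le\sqrt{1-c^2}$ for all $0\le x\le1$ in $N_0$. So $N$ is not singular. By SH, $\nu\circ E$ is invariant on $N$.

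**Step 2: average the diagonal.** For $T\in M'$ put $d_T(h)=\langle T\delta_h,\delta_h\rangle$, and define a state on $M'$ by
$$\sigma(T)=\int_BP(d_T)\,d\nu.$$
The operators $\rho_hT\rho_h^*$ all lie in $M'$. Define their $P$-average $x_T:B\to M'$ by
$$\alpha(x_T(b))=P\big(h\mapsto\alpha(\rho_hT\rho_h^*)\big)(b),\qquad\alpha\in(M')_*.$$
The right side is bounded and linear in α, and $(M')_*$ is separable. So this defines a bounded weakly measurable function.

By (2), $x_T(gb)=\rho_gx_T(b)\rho_g^*$, so $x_T\in N$. Taking $\alpha=\langle\,\cdot\,\delta_e,\delta_e\rangle$ gives $E(x_T)=P(d_T)$. Since $d_{\lambda_g^*T\lambda_g}=d_T(g\,\cdot)$, equations (1), (2) and Step 1 give
$$\sigma(\lambda_g^*T\lambda_g)=\nu\big(E(\lambda_g^*x_T\lambda_g)\big)=\nu\big(E(x_T)\big)=\sigma(T)$$
for all $g\in\Gamma$. So σ is an invariant state on $A'$. ∎

When $M=L(\Lambda)$ for a normal subgroup Λ, we can take $u=\lambda_g$ and the bound in (3) is $0$. This recovers the observation, used in Margulis's normal subgroup theorem, that Λ acts trivially on $\Gamma/\Lambda$.

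## 3. Intermediate algebras

The proof of the next theorem in [AH] uses the existence of normal conditional expectations onto intermediate algebras, due to Yamanouchi and to Cameron–Smith. It also uses the singularity argument. Neither is needed.

**Theorem 2** ([AH, Theorem 1.2]). *Let $X$ be a non-trivial factor of an SH space $B$. Every invariant von Neumann algebra $M$ with $L^\infty(X)\subset M\subset L^\infty(X)\rtimes\Gamma$ equals $L^\infty(X)\rtimes\Lambda$ for a normal subgroup Λ.*

*Proof.* If $Y$ is a factor of $B$ and $N=L^\infty(Y)$, then $\theta_b$ is evaluation at the image of $b$. So SH implies that every non-trivial factor is essentially free. In particular, $L^\infty(X)$ is maximal abelian in its crossed product.

Let $x\in M$ and $g\in\Gamma$. Consider the ultraweakly closed convex hull of the elements $wx\lambda_g^*w^*$, with $w$ a unitary in $L^\infty(X)$. It lies in $M\lambda_g^*$, and $E$ is constant on it. By Markov–Kakutani it contains an element commuting with $L^\infty(X)$. That element lies in $L^\infty(X)$, so it equals $E(x\lambda_g^*)$. Thus $M$ contains every Fourier term $E(x\lambda_g^*)\lambda_g$ of $x$.

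Write the ultraweakly closed ideal $\{f:f\lambda_g\in M\}$ as $p_gL^\infty(X)$, with $p_g$ a projection. Invariance gives $\lambda_kp_g\lambda_k^*=p_{kgk^{-1}}$. Hence $M$ contains
$$(p_g\lambda_g)^*=p_g\lambda_{g^{-1}},\qquad(p_g\lambda_g)(p_{g^{-1}hg}\lambda_{g^{-1}hg})=p_gp_h\lambda_{hg}.$$
So $\Lambda_y=\{g:p_g(y)=1\}$ is a subgroup for almost every $y\in X$, and $\Lambda_{ky}=k\Lambda_yk^{-1}$.

The map $y\mapsto\Lambda_y$ therefore defines a factor of $B$. Each subgroup is fixed under conjugation by its own elements, so this factor can be free only if $\Lambda_y=\{e\}$ almost everywhere. Whether the factor is free or trivial, $\Lambda_y$ is almost everywhere a single normal subgroup Λ. Then $M$ contains $L^\infty(X)\rtimes\Lambda$, and all its elements have Fourier support in Λ. So the two algebras are equal. ∎

## 4. The optimal hypothesis

Nothing above depends on this section. Its argument is longer than that of Section 2, and proves more.

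**Theorem 3.** *If Γ has no non-trivial amenable normal subgroup, then every invariant unital von Neumann subalgebra of $L(\Gamma)$ equals $L(\Lambda)$ for a normal subgroup Λ.*

The conclusion is the ISR property of Amrutam and Jiang [AJ]. It was known for several classes of such groups, including higher rank lattices [KP], acylindrically hyperbolic groups [CDS], groups with non-factorizable regular character [DJ], and mixed identity-free groups [AKP].

**Corollary 4.** *The conclusion of Theorem 1 holds if and only if $\Gamma/\Lambda$ is amenable for every normal subgroup $\Lambda\ne\{e\}$.*

*Proof, given Theorem 3.* Necessity follows from $\ell^\infty(\Gamma/\Lambda)\subset L(\Lambda)'$. For sufficiency we may assume that Γ is non-amenable, since otherwise invariant states always exist. Then Γ has no non-trivial amenable normal subgroup, so $A''=L(\Lambda)$ with $\Lambda\ne\{e\}$. For $T\in A'$ the function $d_T$ is constant on cosets of Λ. Compose $T\mapsto d_T$ with an invariant mean on $\Gamma/\Lambda$. ∎

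The reduction of Theorem 3 to a statement about two characters follows [AHO, CDS, DJ]. The new ingredient is Proposition 6.

### 4.1. A lemma of Trofimov

The following is a form of Trofimov's theorem on bounded automorphisms of graphs [Tr]. We include a proof. Part (a) adapts Willis's tidying argument, and part (b) adapts Dietzmann's lemma.

**Lemma 5.** *Let a group $L$ be generated by a symmetric, conjugation-invariant set $C$. Suppose that $L$ acts on a set, and that $Cp$ is finite for some point $p$. Then $Fp$ is finite for every finitely generated subgroup $F\le[L,L]$.*

*Proof.* Join $x$ to $cx$ for $x\in Lp$ and $c\in C$. Since $Cgp=gCp$, this gives a connected, locally finite, $L$-invariant graph.

Let $W_r$ be the set of its automorphisms that move every vertex a distance at most $r$. This set is symmetric, conjugation-invariant, and compact under pointwise convergence. The group $W=\bigcup_rW_r$ contains the image of $L$.

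Call $s\in W$ *periodic* if $s^mp=p$ for some $m\ge1$. By local finiteness this does not depend on $p$, so it is invariant under conjugation.

(a) *Non-periodicity is an open condition.* Let $t$ be non-periodic, and let $V_n$ be the group of automorphisms fixing $t^{-1}p,\dots,t^{-n}p$. The sets $V_np$ are finite and decreasing, so there is $R\ge1$ with $V_np=V_Rp$ for all $n\ge R$.

Suppose that $s^jp=t^jp$ for $0\le j\le R$. For each $n\ge R$ we find an automorphism $\gamma_n$ with
$$\gamma_ns^jp=t^{j-n}p\qquad(0\le j\le n).$$
Take $\gamma_R=t^{-R}$. For $n>R$, the automorphism $\gamma=t^{-1}\gamma_{n-1}$ satisfies these equations for $j<n$. The automorphism $\eta=t^{-R}s^{R-n}$ satisfies them for $n-R\le j\le n$. So $\gamma\eta^{-1}\in V_R$, and $\gamma s^np=\gamma\eta^{-1}p=vp$ for some $v\in V_n$. Put $\gamma_n=v^{-1}\gamma$.

Since $t^{-n}p\ne p$, we get $s^np\ne p$ for all $n\ge R$. So $s$ is non-periodic.

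(b) By (a), the set $S_r$ of periodic elements of $W_r$ is compact. So a single $m\geq 1$ satisfies $s^mp=p$ for all $s\in S_r$. Let $k$ be the number of restrictions of elements of $S_r$ to the ball of radius $mr$ about $p$.

In a product of more than $km$ elements of $S_r$, some $m$ factors agree on this ball. Move them to the right end using $ss'=(ss's^{-1})s$. The other factors stay in $S_r$. The product of the $m$ chosen factors fixes $p$, so deleting them does not change the image of $p$. Hence $\langle S_r\rangle p$ lies in the ball of radius $kmr$.

It follows that the periodic elements form a normal subgroup $S\le W$, that finitely generated subgroups of $S$ have finite orbit at $p$, and that $W/S$ is torsion-free.

(c) If $cp=c'p$, then $c^{-1}c'$ is periodic. So $C$ has finite image in $W/S$. The image of $L$ there is generated by a finite conjugation-invariant set, so its centre has finite index. By Schur's theorem its commutator subgroup is finite, and hence trivial. Thus $[L,L]$ maps into $S$. ∎

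### 4.2. Characters with disjoint supports

A *character* is a conjugation-invariant positive definite function χ with $\chi(e)=1$.

**Proposition 6.** *Let $G$ have no non-trivial amenable normal subgroup. Let $\varphi,\psi\ge0$ be characters of $G$ with $\varphi(g)\psi(g)=0$ for all $g\ne e$. Then the subgroups generated by $\{\varphi>0\}$ and $\{\psi>0\}$ intersect trivially.*

*Proof.* We use two facts about a non-negative character $\chi=\langle\pi(\cdot)\xi,\xi\rangle$.

(i) If $\chi(g_i^{-1}g_j)=0$ for all $i\ne j$, then $\sum_i\chi(g_i)^2\le1$. This is Bessel's inequality.

(ii) If $\chi(g_y)=\varepsilon$ for all $y$ in a set carrying an ultrafilter ω, then
$$\lim_{y\to\omega}\lim_{y'\to\omega}\chi(g_y^{-1}g_{y'})\ge\varepsilon^2.$$
Indeed, the limit is $\|\zeta\|^2$, where ζ is the weak limit of $\pi(g_y)\xi$, and $\langle\zeta,\xi\rangle=\varepsilon$.

Fix $a,b$ with $\varphi(a)>0$ and $\psi(b)>0$. Let $C_a$ be the set of conjugates of $a^{\pm1}$, and let $L_a=\langle C_a\rangle$. Define $C_b$ and $L_b$ likewise. For an ultrafilter ω on $C_b$, define the subgroup
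$$H_\omega=\{z\in G:\ y\mapsto yzy^{-1}\text{ is constant on some member of }\omega\}.$$

**Claim.** *$C_a$ meets only finitely many left cosets of $H_\omega$.*

Otherwise there are $a_1,a_2,\ldots\in C_a$ with $z_{ij}=a_i^{-1}a_j\notin H_\omega$ for all $i\ne j$. By Ramsey's theorem and (i), we may pass to a subsequence with $\varphi(z_{ij})>0$ for all $i\ne j$.

For $z=z_{ij}$ and $y,y'\in C_b$, put $q=y^{-1}y'$. Then $z^{-1}qzq^{-1}$ is conjugate to $(yzy^{-1})^{-1}(y'zy'^{-1})$. So for ω-almost every $y$, and then ω-almost every $y'$,
$$\psi(q)>\tfrac12\psi(b)^2,\qquad\varphi(z^{-1}qzq^{-1})>0,\qquad z^{-1}qzq^{-1}\ne e.$$
The first two statements follow from (ii), and the third from $z\notin H_\omega$.

Given $n$, choose one $q$ for which these hold for all distinct $i,j\le n$. By hypothesis, ψ vanishes at $z_{ij}^{-1}qz_{ij}q^{-1}$. This element is conjugate to $q_j^{-1}q_i$, where $q_i=a_iqa_i^{-1}$. So (i) gives $n\psi(b)^4/4\le1$, which fails for large $n$. This proves the claim.

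Now let $F$ be a finitely generated subgroup of $[L_a,L_a]\cap[L_b,L_b]$. Apply Lemma 5 to the action of $L_a$ on $G/H_\omega$. It shows that $F\cap H_\omega$ has finite index in $F$, and so is finitely generated. Hence there is $Y_\omega\in\omega$ whose elements all conjugate $F\cap H_\omega$ by the same map.

The space of ultrafilters is compact, so finitely many of the sets $Y_\omega$ cover $C_b$. Let $F_0$ be the intersection of the corresponding groups $F\cap H_\omega$. It has finite index in $F$, and $\{yzy^{-1}:y\in C_b\}$ is finite for every $z\in F_0$.

Apply Lemma 5 again, to the conjugation action of $L_b$ on $G$. Every $z\in F_0$ has finitely many $F$-conjugates. Since $F_0$ is finitely generated, its centre has finite index. So $F$ is virtually abelian.

The normal subgroup $[L_a,L_a]\cap[L_b,L_b]$ is therefore amenable, hence trivial. Then $L_a\cap L_b$ is abelian and normal, hence trivial. So $a$ and $b$ commute.

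Thus the two normal subgroups in the statement commute with each other. Their intersection is abelian and normal, hence trivial. ∎

### 4.3. Proof of Theorem 3

Let $M$ be the subalgebra, τ the canonical trace, and $E_M$ the trace-preserving expectation onto $M$.

**$M$ is a factor.** This is the argument of [AHO]. By Furman's theorem [F], Γ acts faithfully on its Furstenberg boundary $X$. This is a compact Hausdorff space such that every non-empty closed invariant subset of $\operatorname{Prob}(X)$ contains all point masses. Fix $x_0\in X$, and let $f\in C(X)$ act on $\ell^2\Gamma$ by $\delta_h\mapsto f(hx_0)\delta_h$.

Let $Z$ be the centre of $M$. Consider the states σ on $\mathbb B(\ell^2\Gamma)$ that extend τ and satisfy $\sigma(zT)=\sigma(Tz)$ for all $z\in Z$ and all $T$. They form a compact invariant set. It is non-empty by Markov–Kakutani, applied to the unitary group of $Z$.

So for each $x\in X$, some such σ restricts to evaluation at $x$ on $C(X)$. Then $C(X)$ lies in the multiplicative domain of σ, and for $z\in Z$,
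$$f(x)\,\tau(\lambda_gz)=\sigma(f\lambda_gz)=\sigma(zf\lambda_g)=f(gx)\,\tau(z\lambda_g).$$
Faithfulness of the action gives $\tau(z\lambda_g)=0$ for all $g\ne e$. Hence $Z=\mathbb C$.

**Two characters.** This step follows [CDS, DJ]. Put $Q=M'\cap L(\Gamma)$. Since $M$ is a factor, $E_M(v)=\tau(v)$ for $v\in Q$. Let $G$ be the set of $g\in\Gamma$ such that $\lambda_g=u_gv_g$ for some unitaries $u_g\in M$ and $v_g\in Q$. It is a normal subgroup of Γ. Its amenable radical is characteristic in $G$, so it is normal in Γ and therefore trivial.

The unitaries $u_g,v_g$ are unique up to scalars, so they define projective representations of $G$. Hence
$$\varphi(g)=|\tau(u_g)|^2,\qquad\psi(g)=|\tau(v_g)|^2$$
are characters, being the traces of the representations $u\otimes\bar u$ and $v\otimes\bar v$. Moreover $\varphi(g)\psi(g)=|\tau(\lambda_g)|^2=0$ for $g\ne e$.

Suppose that $w=E_M(\lambda_g)\ne0$ for some $g\in\Gamma$. For $x\in M$ we have $wx=(\lambda_gx\lambda_g^*)w$, so $\lambda_g^*w\in Q$. Then $w^*w\in M\cap Q=\mathbb C$. As $M$ is finite, $w$ is a multiple of a unitary. Therefore $g\in G$ and $w=\tau(v_g)u_g$.

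**Conclusion.** Suppose that the Fourier coefficient
$$\tau(\lambda_h^*E_M(\lambda_g))=\tau(E_M(\lambda_h)^*E_M(\lambda_g))$$
is non-zero. Then $g,h\in G$, and the square of its modulus is $\psi(h)\psi(g)\varphi(h^{-1}g)$. So $h^{-1}g$ lies in both subgroups of Proposition 6, and $h=g$.

Thus $E_M(\lambda_g)\in\mathbb C\lambda_g$ for every $g$. Either $E_M(\lambda_g)=0$ or $\lambda_g\in M$. Since $E_M$ is normal, $M=L(\Lambda)$, where Λ is the normal subgroup $\{g:\lambda_g\in M\}$. ∎
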